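\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\sm{\smallsetminus}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\Gout{\Gamma_{\mathrm{out}}}
\def\Gin{\Gamma_{\mathrm{in}}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Slice but not homotopy ribbon]{Slice knots that are not homotopy ribbon in contractible 4-manifolds}
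\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Slice, homotopy ribbon, contractible 4-manifolds, fibred knots, braids}

\begin{abstract}
We construct knots that bound smooth discs in compact contractible 4-manifolds, but bound no homotopy ribbon disc, even a locally flat one, in any contractible 4-manifold. This gives a negative answer to both parts of a question of Gordon, Problem~4.22 on Kirby's list. The knots are fibred and lie in homology spheres other than $S^3$. We describe the group of an arbitrary homotopy ribbon disc for such a knot in an acyclic 4-manifold, and deduce that the ambient manifold has infinite fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a compact acyclic 4-manifold and let $K$ be a knot in the homology sphere $\partial V$. The knot is \emph{slice in $V$} if it bounds a properly embedded disc $D\subset V$. It is \emph{homotopy ribbon in $V$} if $D$ can be chosen so that $\pi_1(\partial V\sm K)\to\pi_1(V\sm D)$ is onto. Both notions have a smooth and a locally flat version. Ribbon discs in $D^4$ are homotopy ribbon, so the slice-ribbon conjecture predicts that the two smooth notions agree when $V=D^4$. Gordon asked whether they agree more generally.

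\begin{question}[{Gordon, \cite[Problem 4.22]{Kir97}}]\label{q:gordon}
Let $V$ be a smooth compact acyclic 4-manifold such that $\pi_1(\partial V)\to\pi_1(V)$ is onto.
\begin{enumerate}[(A)]
\item Is every knot that is slice in $V$ also homotopy ribbon in $V$?
\item Is this true at least when $V$ is contractible?
\end{enumerate}
\end{question}

It is easy to make a particular disc fail to be homotopy ribbon, by adding a 2-knot to it; see for example \cite{LM15}. The difficulty is to exclude every disc for a knot that is known to be slice. Casson and Gordon \cite{CG83} proved that the closed monodromy of a fibred homotopy ribbon knot extends over a handlebody. This criterion has been developed in \cite{CL85, Miy94} and, most recently, by Agol and Ren \cite{AR26}, but it has not excluded a knot known to be slice. In the other direction, proposed counterexamples to the slice-ribbon conjecture such as those of \cite{GST10} are homotopy ribbon by construction. We know of no earlier counterexample to either part of Question~\ref{q:gordon}.

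\subsection{Knots in contractible 4-manifolds}

Our main result answers both parts in the negative.

\begin{theoremA}
For every sufficiently large prime $d\equiv 1 \pmod 4$, there are a smooth compact contractible 4-manifold $V$ and a fibred knot $K\subset\partial V$ of genus $2d$ with the following properties.
\begin{enumerate}[(a)]
\item The knot $K$ is smoothly slice in $V$.
\item If $K$ bounds a locally flat homotopy ribbon disc in a compact acyclic topological 4-manifold $V'$ with $\partial V'=\partial V$, then $\pi_1(V')$ contains a nonabelian free group.
\end{enumerate}
In particular, $K$ is not homotopy ribbon in $V$, nor in any other contractible 4-manifold.
\end{theoremA}

The closed monodromies of these knots do extend over handlebodies, so the Casson--Gordon criterion alone does not detect them. We need to describe all such handlebodies.

\subsection{A homotopy ribbon obstruction}

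The zero surgery on $K$ will be a surface bundle $M_\theta$ built from an orientation-reversing analogue $\theta$ of a braid on $d$ strands. We complete $\theta$ to a diffeomorphism of a surface $F$ by gluing a one-holed torus into each hole of the disc. The group $\pi_1(M_\theta)$ is generated by $\Pi=\pi_1(F)$ and one further element $y$, and $z\in\Pi$ denotes the class of $\partial F$. Section~\ref{sec:background} has the definitions.

\begin{definition}\label{def:filling}
A \emph{homotopy ribbon filling} of a closed 3-manifold $M$ is a compact topological 4-manifold $W$ such that $\partial W=M$, $H_*(W;\Z)\cong H_*(S^1;\Z)$, and $\pi_1(M)\to\pi_1(W)$ is onto.
\end{definition}

\begin{theoremB}
Let $\theta$ be a cyclic reversing braid on a prime number of strands, and let $W$ be a homotopy ribbon filling of $M_\theta$. Then there are an integer $n$, a completion $\Theta'$ of $\theta$, and an isomorphism $\pi_1(W)\cong\Pi\rtimes_{\Theta'}\langle x\rangle$ under which $\pi_1(M_\theta)\to\pi_1(W)$ is the identity on $\Pi$ and sends $y$ to $z^nx$.
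\end{theoremB}

The point is that $n$ is an integer. There is also a smooth homology circle bounded by $M_\theta$ in which $z$ has a cube root $v$ and $y$ maps to $v^2x$, so that in effect $n=2/3$. Attaching a 2-handle to it along a section gives the manifold $V$, and the cocore is the slice disc.

We will design $\theta$ and the section so that the 2-handle imposes a relation of the form
\[\beta x\beta^{-1}=z^{2-3n}.\]
For $n=2/3$ this reads $x=1$, and the whole group collapses. For an integer $n$ it only asks that two elements of infinite order be conjugate, which can be arranged in an HNN extension.

\begin{remark}
Theorem~A does not settle the case $V=D^4$. For a knot in $S^3$ the meridian normally generates the knot group, so any acyclic manifold in which the knot is homotopy ribbon is automatically contractible.
\end{remark}

\section{Background and notation}\label{sec:background}

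\subsection{Notation}

We use one letter for a basepoint-preserving diffeomorphism $f$ and for the automorphism it induces on the fundamental group $\pi$. The group of its mapping torus is $\pi\rtimes_f\langle x\rangle$, where $xwx^{-1}=f(w)$. Normal closures are written $\ncl{\,\cdot\,}$. We use standard facts about mapping classes from \cite{FM12}, and the normal form theorems for amalgamated products and HNN extensions from \cite[Chapter IV]{LS77}.

\subsection{Reversing braids}

Let $E$ be a disc with $d$ holes, based on its outer boundary. The group $P=\pi_1(E)$ has a standard ordered basis $\nu_1,\dots,\nu_d$. The outer boundary represents the \emph{boundary word} $z=\nu_1\cdots\nu_d$.

\begin{definition}
A \emph{reversing braid} on $d$ strands is an automorphism $\theta$ of $P$ such that
\[\theta(z)=z^{-1}\quad\text{and}\quad \theta(\nu_i)=u_i\,\nu_{\pi(i)}^{-1}\,u_i^{-1}\]
for some elements $u_i\in P$ and some permutation $\pi$. It is \emph{cyclic} if $d$ is odd and $\pi$ is a $d$-cycle. We write $\Gamma(\theta)=P\rtimes_\theta\langle x\rangle$.
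\end{definition}

A reflection of $E$ induces the reversing braid $R(\nu_i)=\nu_{d+1-i}^{-1}$. By Artin's characterisation of braid automorphisms \cite{Art47}, $R\theta$ is an ordinary braid. Hence $\theta$ is induced by an orientation-reversing diffeomorphism of $E$ that reflects the outer boundary.

Suppose that $\theta$ is cyclic. The element $u_i^{-1}x$ conjugates $\nu_i$ to $\nu_{\pi(i)}^{-1}$. Going once around the cycle, we obtain a \emph{longitude at $\nu_i$},
\begin{equation}\label{eq:longitude}
\ell=\big(u_{\pi^{d-1}(i)}^{-1}x\big)\cdots\big(u_{\pi(i)}^{-1}x\big)\big(u_i^{-1}x\big),
\end{equation}
which conjugates $\nu_i$ to $\nu_i^{-1}$. Other choices of the $u_k$ multiply $\ell$ by a power of $\nu_i$, and so do not change $\ell^2$. The mapping torus of $\theta$ is bounded by two Klein bottles. Their groups are the \emph{outer} and \emph{inner} subgroups
\[\cO(\theta)=\langle z,x\rangle\quad\text{and}\quad\cI(\theta)=\langle\nu_i,\ell\rangle.\]

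\begin{lemma}\label{lem:pA}
If $\theta$ is cyclic and $d$ is prime, then the braid $\theta^2$ is pseudo-Anosov.
\end{lemma}

\begin{proof}
The permutation $\pi^2$ is a $d$-cycle. The outermost curves of a reducing system would therefore partition the holes into sets of one size, strictly between $1$ and $d$. This is impossible as $d$ is prime.

Write $\theta=Rb$ with $b$ a braid. Conjugation by $R$ negates exponent sums, so $\theta^2=(RbR)b$ has exponent sum zero. If $\theta^2$ were periodic, a power of it would be a power of the full twist with exponent sum zero, hence trivial. Braid groups are torsion free and $\theta^2\neq1$, so this is impossible too.
\end{proof}

\subsection{The 3-manifold $M_\theta$}\label{sec:M}

Let $\theta$ be cyclic. Glue one-holed tori $T_1,\dots,T_d$ into the holes of $E$ to obtain a surface $F$, and put $\Pi=\pi_1(F)\supset P$. A \emph{completion} of $\theta$ is a diffeomorphism $\Theta$ of $F$ that fixes the basepoint, preserves $E$, and induces $\theta$ on $P$. Cutting its mapping torus along the inner Klein bottle gives
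\begin{equation}\label{eq:completion}
\Pi\rtimes_\Theta\langle x\rangle=\Gamma(\theta)*_{\cI(\theta)}\cG_\Theta,
\end{equation}
where $\cG_\Theta$ is the group of the mapping torus of $\Theta^d|_{T_i}$.

The automorphism $\varphi(p)=q$, $\varphi(q)=pq$ of $\pi_1(T_i)=\langle p,q\rangle$ inverts $[p,q]$. It is the monodromy of the Gieseking manifold, and $\varphi^2$ is the pseudo-Anosov monodromy of the figure-eight knot. From now on $\Theta$ denotes a fixed completion whose first return map to $T_i$ is $\varphi$. Thus
\begin{equation}\label{eq:gieseking}
\cG_\Theta=\langle p,q\rangle\rtimes_\varphi\langle t\rangle,\qquad t^2=\ell^2 .
\end{equation}

Identify $\partial F$ with $\R/\Z$ so that the basepoint is $0$ and $\Theta$ acts by $-1$. Glue $F\times[-\frac14,\frac14]$ to the torus $\mathbb T=(\R/\Z)^2$ along $\partial F\times[-\frac14,\frac14]$. Define a map $\Phi$ of the union by
\[\Phi(w,r)=(\Theta(w),-r)\ \text{ on } F\times[-\tfrac14,\tfrac14],\qquad \Phi=-1\ \text{ on }\mathbb T.\]
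It restricts to an orientation-preserving diffeomorphism of the closed genus $2d$ surface
\[S=\big(F\times\{\pm\tfrac14\}\big)\cup\big(\R/\Z\times[\tfrac14,\tfrac34]\big).\]
Let $M_\theta$ be the mapping torus of $\Phi|_S$.

The curve $\R/\Z\times\{\frac12\}$, which we also call $z$, cuts $S$ into two copies $F_+\supset F\times\{\frac14\}$ and $F_-$ of $F$. They are exchanged by $\Phi$. Base $S$ at the fixed point $(0,\frac12)$ and identify $\pi_1(F_+)$ with $\Pi$. Then $\pi_1(M_\theta)=\pi_1(S)\rtimes_\Phi\langle y\rangle$, and
\begin{equation}\label{eq:y}
yzy^{-1}=z^{-1},\qquad y^2wy^{-2}=\Theta^2(w)\quad\text{for } w\in\Pi .
\end{equation}

\begin{lemma}\label{lem:irreducible}
We have $H_1(M_\theta;\Z)\cong\Z$. If $d$ is prime, then $H_1(F;\Q)$ has no proper nonzero $\Theta^2$-invariant subspace.
\end{lemma}

\begin{proof}
The map $\Theta^2$ permutes the $T_i$ cyclically, with first return map $\varphi^2$. Its characteristic polynomial on $H_1(F)$ is thus $\chi(X)=X^{2d}-3X^d+1$. That of $\Phi$ on $H_1(S)$ is $\chi(X^2)$, and $\chi(1)=-1$. This proves the first claim.

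The roots of $X^2-3X+1$ are $\epsilon^{\pm2}$, where $\epsilon$ is the fundamental unit of $\Q(\sqrt5)$. As $d$ is an odd prime, $\epsilon^2$ is not a $d$th power in this field, so $X^d-\epsilon^2$ is irreducible over it. A root of this polynomial has degree $2d$ over $\Q$. Therefore $\chi$ is irreducible.
\end{proof}

\subsection{The characteristic submanifold}

We need the following consequence of the theory of Jaco--Shalen \cite{JS79} and Johannson \cite{Joh79}.

\begin{theorem}[Jaco--Shalen, Johannson]\label{thm:JSJ}
Let $H$ be a handlebody, and let $z\subset\partial H$ be an essential simple closed curve such that $\partial H\sm z$ is incompressible in $H$. Then there are an $I$-bundle $\cB\subset H$ and a union $\mathcal A$ of disjoint essential annuli in $\partial H\sm\cB$ with the following properties.
\begin{enumerate}[(i)]
\item Every component of $\cB$ has negative Euler characteristic. The intersection $\cB\cap\partial H$ is the horizontal boundary $\partial_h\cB$, and is an incompressible subsurface of $\partial H\sm z$.
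\item Every diffeomorphism of $(H,z)$ has a positive power whose restriction to $\partial H$ is isotopic to a map supported in $\partial_h\cB\cup\mathcal A$.
\end{enumerate}
\end{theorem}

Here $\cB$ consists of the components of the characteristic submanifold with negative Euler characteristic. Part (ii) combines two results: twists along essential annuli generate a subgroup of finite index in the mapping class group \cite[\S27]{Joh79}, and every essential annulus can be isotoped into the characteristic submanifold \cite[\S10]{Joh79}.

\section{A homotopy ribbon obstruction}\label{sec:obstruction}

In this section we prove Theorem~B. Throughout, $\theta$ is a cyclic reversing braid and $d$ is prime.

\subsection{From fillings to handlebodies}

The first step is a form of the Casson--Gordon theorem \cite[Theorem 5.1]{CG83} that identifies the group exactly. This sharpening comes from work of Kochloukova \cite{Koc06}, as noted in \cite[Section 2]{AR26}. We give a proof that does not use a handle decomposition.

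\begin{proposition}\label{prop:CG}
Let $W$ be a homotopy ribbon filling of $M_\theta$. Then $\Phi|_S$ extends over a handlebody $H$ bounded by $S$ such that
\[\ker\big(\pi_1(M_\theta)\to\pi_1(W)\big)=\ker\big(\pi_1(S)\to\pi_1(H)\big).\]
\end{proposition}

\begin{proof}
Put $G=\pi_1(W)$. The surjection $H_1(M_\theta)\to H_1(W)$ is an isomorphism. So the kernel on the left lies in $\pi_1(S)$, and the commutator subgroup $G'$ is the image of $\pi_1(S)$. In particular $G'$ is finitely generated.

For every $\Z G$-module $A$ and every $k\geq3$, duality and surjectivity give $H^k(W;A)\cong H_{4-k}(W,M_\theta;A)=0$. Since $W$ has the homotopy type of a finite complex, the chain complex of its universal cover is therefore equivalent to a complex $C_2\to C_1\to C_0$ of finitely generated free $\Z G$-modules. Its Euler characteristic is zero.

Let $\widehat C_*$ be the result of extending scalars to either of the two Novikov completions of $\Z G$ associated with $G\to\Z$. Because $G'$ is finitely generated, Sikorav's theorem \cite{Sik87} gives $H_0(\widehat C_*)=H_1(\widehat C_*)=0$. A splitting of $\widehat C_1\to\widehat C_0$ then yields an epimorphism $\widehat C_0\oplus\widehat C_2\to\widehat C_1$ between free modules of the same rank. A square matrix over a Novikov ring with a one-sided inverse is invertible \cite{Koc06}. So this epimorphism is an isomorphism, and $\widehat C_*$ is contractible.

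It follows that $C_2\to C_1$ is injective, so $C_*$ is a free resolution of $\Z$. Thus $G$ is of type FP, has cohomological dimension at most two, and has vanishing cohomology with coefficients in both Novikov rings. For a group of type FP, vanishing of the top Novikov cohomology in both directions implies that the kernel of the map to $\Z$ has smaller cohomological dimension \cite{Fis26}. Hence $G'$ is free, by Stallings' theorem \cite{Sta68}.

By Milnor duality \cite{Mil68} in the infinite cyclic cover of $W$, the image of $H_1(S;\Q)$ in $H_1(G';\Q)$ has dimension $2d$. So the rank of $G'$ equals the genus of $S$. Any epimorphism from a closed orientable surface group to a free group whose rank is the genus has the same kernel as the inclusion into some handlebody \cite{Jac69}, \cite[Lemma 2.2]{LR02}. Our kernel is normal in $\pi_1(M_\theta)$, hence $\Phi$-invariant. By Dehn's lemma, $\Phi$ extends over this handlebody.
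\end{proof}

\subsection{The handlebodies are products}

The use of the characteristic submanifold in the next proof follows Bonahon \cite{Bon83}; compare \cite{Miy94, AR26}.

\begin{proposition}\label{prop:product}
If $\Phi|_S$ extends over a handlebody $H$, then the map $\Pi=\pi_1(F_+)\to\pi_1(H)$ is an isomorphism.
\end{proposition}

\begin{proof}
The kernel of $H_1(F_+;\Q)\to H_1(H;\Q)$ is isotropic and $\Theta^2$-invariant. By Lemma~\ref{lem:irreducible} it is zero, so this map is an isomorphism. The image of $\Pi$ in $\pi_1(H)$ is then a free group of rank $2d$, and $\Pi$ injects because free groups of finite rank are Hopfian. Applying $\Phi$ gives the same statements for $F_-$. In particular Theorem~\ref{thm:JSJ} applies to $(H,z)$.

Write $E^\pm$ and $T_i^\pm$ for the pieces of $F_\pm$. Call $z$ and the $2d$ curves $\partial T_i^\pm$ the \emph{reducing curves}. Each is null-homologous, and so has a conjugation-invariant class in the second rational lower central quotient $\bigwedge^2H_1(H;\Q)$ of $\pi_1(H)$. If $p_i,q_i$ is a symplectic basis for $H_1(T_i^+)$, then up to sign the class of $\partial T_i^+$ is $p_i\wedge q_i$, and that of $z$ is $\sum_i p_i\wedge q_i$. The same holds for $F_-$. Consequently:
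\begin{itemize}
\item[($*$)] no two of $z,\partial T_1^+,\dots,\partial T_d^+$ are freely homotopic in $H$ as unoriented curves, and neither are any two of $z,\partial T_1^-,\dots,\partial T_d^-$.
\end{itemize}

By Lemma~\ref{lem:pA}, the first return map of $\Phi$ to each of the pieces $E^\pm$ and $T_i^\pm$ is pseudo-Anosov. So the reducing curves are the only essential simple closed curves fixed up to isotopy by a power of $\Phi$. By Theorem~\ref{thm:JSJ}(ii), the boundary curves of $\partial_h\cB$ and the cores of $\mathcal A$ are reducing curves. Moreover every piece lies in $\partial_h\cB$ up to isotopy, since no power of $\Phi$ is trivial on a piece. Thus $S\sm\partial_h\cB$ is a union of annuli around distinct reducing curves, one of which is $z$.

Let $U$ be a component of the closure of $H\sm\cB$. Its boundary is made of annuli in $S$ alternating with vertical annuli of $\cB$, so it consists of tori. The vertical annuli are incompressible, so $U$ is irreducible and $\pi_1(U)$ embeds in the free group $\pi_1(H)$. Therefore $U$ is a solid torus. All the annuli in $\partial U$ are parallel, so ($*$) restricts the reducing curves that can lie in $\partial U$.

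If $\partial U$ contains $z$, then it contains no other reducing curve. Its single vertical annulus joins $E^+$ to $E^-$. The adjacent component $\cB_0$ of $\cB$ therefore has disconnected horizontal boundary. It is a product, with one end containing $E^+$ and the other containing $E^-$.

Any other $U$ contains some $\partial T_i^\pm$, and so is adjacent to $\cB_0$. Hence $\partial U$ contains a curve $\partial T_i^+$ and a curve $\partial T_k^-$, and by ($*$) no others. Its second vertical annulus joins $T_i^+$ to $T_k^-$, which must be the two ends of a product component of $\cB$.

This accounts for all of $H$. By van Kampen's theorem, $\pi_1(H)$ is obtained from $\Pi$ by adjoining, for each $U$, an $m_U$th root of the reducing curve of $F_+$ that lies in $\partial U$, where $m_U\geq1$. These curves are null-homologous in $F_+$, so
\[H_1(H;\Z)\cong H_1(F_+;\Z)\oplus\bigoplus_U\Z/m_U.\]
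As $H$ is a handlebody, every $m_U$ equals $1$.
\end{proof}

\subsection{Square roots of the monodromy}

\begin{lemma}\label{lem:roots}
Let $\Psi$ be an automorphism of $\Pi$ with $\Psi(z)=z^{-1}$ and $\Psi^2=\Theta^2$. Then there is an integer $n$ such that $w\mapsto z^{-n}\Psi(w)z^n$ is induced by a completion of $\theta$.
\end{lemma}

\begin{proof}
The automorphism $\sigma=\Psi\Theta^{-1}$ fixes $z$, so it is induced by a diffeomorphism of $F$ that is the identity on $\partial F$. It commutes with $\Theta^2$, and $\Psi^2=\Theta^2$ gives $\Theta\sigma\Theta^{-1}=\sigma^{-1}$. In particular $\sigma$ preserves the canonical reduction system $\bigcup\partial T_i$ of $\Theta^2$, so we may assume that $\sigma(E)=E$. Its restriction to $E$ is a braid $b$ that commutes with $\theta^2$ and satisfies $\theta b\theta^{-1}=b^{-1}$.

Regard $b$ and $\theta$ as mapping classes of the sphere with $d+1$ punctures. Both commute with the pseudo-Anosov class $\theta^2$, so they preserve each of its two foliations and scale the transverse measures. The relation $\theta b\theta^{-1}=b^{-1}$ forces the scale factors of $b$ to be $1$. Thus $b$ preserves the associated singular flat metric, and has finite order.

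The permutation of $b$ commutes with the $d$-cycle $\pi^2$, so it is a power of $\pi$. It is also inverted by conjugation by $\pi$. Since $d$ is odd, it is trivial. A mapping class of finite order that preserves the orientation of the sphere and fixes three punctures is trivial. So the braid $b$ is a power of the full twist, which means that it acts on $P$ as conjugation by some $z^n$. Composing $\sigma\Theta$ with the opposite power of the Dehn twist along $\partial F$ gives the required completion.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Propositions~\ref{prop:CG} and~\ref{prop:product}, $\Pi$ maps isomorphically to the commutator subgroup of $\pi_1(W)$. So $\pi_1(W)=\Pi\rtimes_\Psi\langle y\rangle$ for some automorphism $\Psi$. By \eqref{eq:y}, Lemma~\ref{lem:roots} applies to $\Psi$. Put $x=z^{-n}y$.
\end{proof}

\section{Construction of the braids}\label{sec:braids}

We first build a reversing braid whose group has a suitable amalgam decomposition. We then add strands in order to alter its boundary word.

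\subsection{Braids on three and nine strands}

Define a cyclic reversing braid $\tau$ on the basis $\mu_1,\mu_2,\mu_3$ by
\[\tau(\mu_1)=\mu_2^{-1},\qquad\tau(\mu_2)=\mu_2\mu_3^{-1}\mu_2^{-1},\qquad\tau(\mu_3)=\mu_1^{-1}.\]
Its longitude at $\mu_1$ is $\lambda=x\mu_2^{-1}x^2$, and we take $\cI(\tau)=\langle\mu_1,\lambda\rangle$.

\begin{lemma}\label{lem:tau}
The group $\Gamma(\tau)$ has the following properties.
\begin{enumerate}[(i)]
\item In any quotient in which $x^2=1$, we also have $\lambda^2=1$.
\item $\cO(\tau)\cap\cI(\tau)=1$.
\item For all large $j$, the subgroup generated by $\cO(\tau)$ and $\mu_1^j$ is the free product $\cO(\tau)*\langle\mu_1^j\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute $\tau^2(\mu_3)=\mu_2$ and $\tau^2(\mu_1)=\mu_2\mu_3\mu_2^{-1}$. If $x^2=1$, then $\mu_1=\mu_2=\mu_3$, and $x$ inverts this element. So $\lambda^2=(x\mu_2^{-1})^2=1$, proving (i).

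By Lemma~\ref{lem:pA} and Thurston's hyperbolisation theorem \cite{Ota96}, the mapping torus of $\tau^2$ is hyperbolic of finite volume. By Mostow--Prasad rigidity, the torsion free group $\Gamma(\tau)$ is a lattice in $\mathrm{Isom}(\mathbb H^3)$. The subgroups $\cO(\tau)$ and $\cI(\tau)$ stabilise distinct parabolic fixed points, say $\infty$ and $0$ in $\mathbb C\cup\{\infty\}$. Their nontrivial elements have parabolic squares, and (ii) follows.

The group $\cO(\tau)$ acts freely and properly on $\mathbb C$. So there is a small disc $B$ about $0$ that every nontrivial element of $\cO(\tau)$ moves off itself. As $\mu_1$ is parabolic with fixed point $0$, for large $j$ every nontrivial power of $\mu_1^j$ maps the complement of $B$ into $B$. The ping-pong lemma gives (iii).
\end{proof}

Next we replace each strand of $\tau$ by three strands. Let $P_0$ be free on $\mu_{ik}$, for $1\leq i,k\leq3$, ordered lexicographically. Put $\mu_i=\mu_{i1}\mu_{i2}\mu_{i3}$, so that the boundary word is $z_0=\mu_1\mu_2\mu_3$. Let $\iota_i$ be the homomorphism from the free group of rank three to $P_0$ that sends the $k$th generator to $\mu_{ik}$. With $R$ the reflection on three strands, define
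\[\theta_0(\iota_1w)=\iota_2(Rw),\qquad\theta_0(\iota_2w)=\mu_2\,\iota_3(Rw)\,\mu_2^{-1},\qquad\theta_0(\iota_3w)=\iota_1(\tau w).\]
Then $\theta_0$ acts on $\mu_1,\mu_2,\mu_3$ as $\tau$ does, and in $\Gamma(\theta_0)$ we have $\lambda\,\iota_1(w)\,\lambda^{-1}=\iota_1(\tau w)$. It follows that $\theta_0$ is a cyclic reversing braid on nine strands.

The three curves $\mu_i$ sweep out a Klein bottle in the mapping torus. Cutting along it gives
\begin{equation}\label{eq:amalgam}
\Gamma(\theta_0)=\Gout*_{\cK}\Gin,\qquad \Gout=\langle\mu_1,\mu_2,\mu_3,x\rangle,\quad\Gin=\langle\mu_{11},\mu_{12},\mu_{13},\lambda\rangle .
\end{equation}
Both factors are copies of $\Gamma(\tau)$. The group $\cK=\langle\mu_1,\lambda\rangle$ is the inner subgroup of $\Gout$ and the outer subgroup of $\Gin$. The inner subgroup of $\Gin$ is $\cI(\theta_0)$, taken at $\mu_{11}$.

Fix $j>0$ as in Lemma~\ref{lem:tau}(iii), and put $\beta=\mu_{11}^{-j}$. Then
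\begin{equation}\label{eq:free}
\langle\cK,\beta\rangle=\cK*\langle\beta\rangle\quad\text{in }\Gin .
\end{equation}
Since $\theta_0(\mu_{11})=\mu_{23}^{-1}$, the element
\begin{equation}\label{eq:zeta}
\zeta=z_0^2\,x\beta x^{-1}\beta^{-1}=z_0^2\,\mu_{23}^j\,\mu_{11}^j
\end{equation}
is a positive word of length $l=18+2j$ in the basis of $P_0$. Write it as $\zeta=c_1\cdots c_l$, where each $c_i$ is a basis element.

\subsection{Adding strands}

\begin{proposition}\label{prop:strands}
There are a cyclic reversing braid $\theta$ on $d=9+2l$ strands, with group $P\supset P_0$ and boundary word $z$, and an element $g\in P$, with the following properties. The inclusion of $P_0$ and the assignment $x\mapsto x$ induce an isomorphism
\[\Gamma(\theta_0)/\ncl{\zeta^{-2}x^2}\ \xrightarrow{\ \cong\ }\ Q:=\Gamma(\theta)/\ncl{g^{-2}x^2}.\]
In $Q$ we have
\begin{equation}\label{eq:gz}
g=\zeta,\qquad z=\zeta\,z_0\,x\zeta^{-1}x^{-1},
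\end{equation}
and a longitude of $\theta$ at $\mu_{11}$ is equal to a longitude of $\theta_0$ at $\mu_{11}$.
\end{proposition}

\begin{proof}
Let $P$ have the ordered basis
\[a_1,\dots,a_l,\ \mu_{11},\dots,\mu_{33},\ b_l,\dots,b_1,\]
and put $g=a_1\cdots a_l$. Thus $z=g\,z_0\,b_l\cdots b_1$. Extend $\theta_0$ to an automorphism $\theta_1$ of $P$ by
\[\theta_1(a_i)=b_i^{-1},\qquad\theta_1(b_i)=g^2a_i^{-1}g^{-2}.\]
Then $\theta_1(z)=b_1^{-1}\cdots b_l^{-1}z_0^{-1}g^{-1}=z^{-1}$, so $\theta_1$ is a reversing braid.

Define an automorphism $h_i$ of $P$ by
\[h_i(a_i)=c_i,\qquad h_i(c_i)=c_i^{-1}a_ic_i,\qquad h_i(\nu)=(c_i^{-1}a_i)\,\nu\,(c_i^{-1}a_i)^{-1},\]
where $\nu$ runs over the basis elements strictly between $a_i$ and $c_i$. The other basis elements are fixed. Then $h_i(z)=z$, so $h_i$ is a braid; it is a half twist exchanging $a_i$ and $c_i$. Note that $h_i$ induces the identity on $P/\ncl{c_i^{-1}a_i}$.

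Put $h=h_1\circ\cdots\circ h_l$ and $\theta=\theta_1\circ h$. The permutation of $\theta_1$ consists of a 9-cycle and the 2-cycles $(a_i\ b_i)$. Each successive transposition $(a_i\ c_i)$ merges one 2-cycle into the long cycle. Hence $\theta$ is cyclic.

We now compute $Q$. We claim that it satisfies the relations
\begin{equation}\label{eq:relations}
b_i=xa_i^{-1}x^{-1},\qquad a_i=c_i,\qquad xwx^{-1}=\theta_0(w)\quad(w\in P_0).
\end{equation}
Since $h$ fixes $b_i$, in $Q$ we have $xb_ix^{-1}=g^2a_i^{-1}g^{-2}=x^2a_i^{-1}x^{-2}$. This is the first relation.

Let $\psi\colon P\to Q$ be $\theta_1$ followed by the natural map. The first relation gives
\[\psi(a_i)=b_i^{-1}=xa_ix^{-1}=\psi(h(a_i)).\]
As $h_k$ fixes $a_i$ for $k>i$, we have $h(a_i)=h_1\cdots h_{i-1}(c_i)$. Suppose inductively that $\psi(a_k)=\psi(c_k)$ for all $k<i$. Then $\psi\circ h_k=\psi$ for these $k$, and so $\psi(a_i)=\psi(c_i)$. We conclude that this holds for every $i$, and that $\psi\circ h=\psi$. Therefore $\psi(w)=\psi(h(w))=xwx^{-1}$ in $Q$ for all $w\in P$. The other two relations of \eqref{eq:relations} follow.

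Conversely, assume \eqref{eq:relations} and $g^2=x^2$. Checking on the basis shows that $xwx^{-1}=\theta_1(w)$ and $h(w)=w$ for all $w\in P$, and hence that $xwx^{-1}=\theta(w)$. So these relations present $Q$. Eliminating the $a_i$ and $b_i$ gives the stated isomorphism and \eqref{eq:gz}.

It remains to compare the longitudes. Let $\mathcal N\subset P$ be the normal closure of all the $c_i^{-1}a_i$. For each basis element $\nu$ we can write $h(\nu)=n_\nu\nu'n_\nu^{-1}$, where $n_\nu\in\mathcal N$ and $\nu'$ is a basis element congruent to $\nu$ modulo $\mathcal N$. Indeed each $h_i$ has this property and preserves $\mathcal N$. As $\psi(n_\nu)=1$, the factor of \eqref{eq:longitude} for $\theta$ at $\nu$ equals, in $Q$, the corresponding factor for $\theta_1$ at $\nu'$.

Follow the cycle of $\theta$, starting from $\mu_{11}$. Suppose we are at a basis element $\nu$ that is congruent modulo $\mathcal N$ to a basis element $\mu$ of $P_0$. There are two cases.
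\begin{itemize}
\item If $\nu'=a_i$, the next two steps are $\nu\to b_i\to a_i$. They contribute $(g^{-2}x)x=1$, and end at an element that is still congruent to $\mu$.
\item If $\nu'=\mu$, the next step goes to the successor of $\mu$ under $\theta_0$. It contributes the factor for $\theta_0$ at $\mu$.
\end{itemize}
Each basis element occurs exactly once as $\nu'$. So the second case occurs nine times, in the order of the cycle of $\theta_0$, and the two longitudes agree in $Q$.
\end{proof}

\section{Slice knots that are not homotopy ribbon}\label{sec:proof}

The braid $\theta$ of Proposition~\ref{prop:strands} has $d=45+4j$ strands, where $j$ is any sufficiently large integer. So we may take $d$ to be any sufficiently large prime congruent to $1$ modulo $4$. Fix such a $d$, and put
\[\gamma=g^{-1}y\in\pi_1(M_\theta).\]
This element maps to a generator of the fundamental group of the base circle. We represent it by a smooth section of $M_\theta\to S^1$.

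\subsection{The contractible manifold}

Let $U$ be a solid torus bounded by the torus $\mathbb T$ of Section~\ref{sec:M}, such that the classes $(1,0)$ and $(0,1)$ map to $v^3$ and $v^2$ in $\pi_1(U)=\langle v\rangle$. The involution $-1$ of $\mathbb T$ extends over $U$ and inverts $v$. So $\Phi$ extends to a diffeomorphism of the 3-manifold
\[N=\big(F\times[-\tfrac14,\tfrac14]\big)\cup U,\qquad\partial N=S.\]
Let $W_0$ be its mapping torus, a smooth oriented 4-manifold bounded by $M_\theta$. The part coming from $F\times[-\frac14,\frac14]$ is a twisted $I$-bundle, as in Kawauchi's proof that strongly negative amphichiral knots are rationally slice \cite{Kaw09}.

With basepoint $(0,0)\in\mathbb T$, we have
\[\pi_1(W_0)=\big\langle\,\Pi\rtimes_\Theta\langle x\rangle,\ v\ \big|\ z=v^3,\ xvx^{-1}=v^{-1}\,\big\rangle .\]
Join the two basepoints by the path $\delta=\{0\}\times[0,\frac12]$. The loop $\delta\cdot\Phi(\delta)^{-1}$ has class $(0,1)$ in $\mathbb T$. So $\pi_1(M_\theta)\to\pi_1(W_0)$ is the identity on $\Pi$ and sends $y$ to $v^2x$.

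Let $V$ be obtained from $W_0$ by attaching a 2-handle along $\gamma$, with any framing. Let $K\subset\partial V$ be the boundary of the cocore. Then $K$ is smoothly slice in $V$. Its exterior is the exterior of the section $\gamma$ in $M_\theta$, so $K$ is fibred of genus $2d$.

\begin{proposition}\label{prop:contractible}
The manifold $V$ is contractible.
\end{proposition}

\begin{proof}
In $\pi_1(V)$ we have $g=v^2x$, and so $g^2=x^2$. Thus $\Gamma(\theta)\to\pi_1(V)$ factors through $Q$. From \eqref{eq:gz} we get
\[z_0=g^{-1}\,z\,xgx^{-1}=(x^{-1}v^{-2})\,v^3\,(xv^2)=v.\]
Substituting this into \eqref{eq:zeta} gives
\[v^2x=g=\zeta=v^2x\,\beta x^{-1}\beta^{-1}.\]
Therefore $x=1$.

Apply Lemma~\ref{lem:tau}(i) first to $\Gout$ and then to $\Gin$. It shows that the longitudes of $\theta_0$ at $\mu_{11}$ have trivial square in $\pi_1(V)$. By Proposition~\ref{prop:strands} the same is true for $\theta$, so $t^2=1$ in the notation of \eqref{eq:gieseking}. Then $p=\varphi^2(p)=pq$ and $q=\varphi^2(q)=qpq$, whence $p=q=1$.

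The groups $\pi_1(T_i)$ are conjugate in $\pi_1(W_0)$, and together they normally generate $\Pi$. So $\Pi$ maps trivially to $\pi_1(V)$, and finally $v=z_0=1$. We have shown that $V$ is simply connected.

Since $\partial V$ is connected, duality shows that $H_3(V)=0$ and that $H_2(V)$ is free. A mapping torus has Euler characteristic zero, so $V$ has Euler characteristic one. Hence $H_2(V)=0$, and $V$ is contractible.
\end{proof}

\subsection{Infinite quotients}

\begin{proposition}\label{prop:quotient}
For each integer $n$ there are a group $L_n$ and a homomorphism $f\colon\Gamma(\theta)\to L_n$ that is injective on $\cI(\theta)$ and satisfies $f(g)=f(z^nx)$.
\end{proposition}

\begin{proof}
We enlarge $\Gout$ in three steps. Let $\mathcal J=\langle u,x\mid xux^{-1}=u^{-1}\rangle$. Since $2n-1\neq0$, the outer subgroup $\langle z_0,x\rangle$ of $\Gout$ embeds in $\mathcal J$ by $z_0\mapsto u^{2n-1}$ and $x\mapsto x$. Form the amalgam
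\[A_1=\mathcal J*_{\langle z_0,x\rangle}\Gout.\]
By Lemma~\ref{lem:tau}(ii), we have $\cK\cap\mathcal J=1$ in $A_1$.

Since $n$ is an integer, $2-3n\neq0$. So $x$ and $u^{2-3n}$ both have infinite order, and we can form the HNN extension
\[A_2=\langle A_1,s\mid sxs^{-1}=u^{2-3n}\rangle .\]
Both associated subgroups lie in $\mathcal J$, so they meet $\cK$ trivially. By Britton's lemma, $\langle\cK,s\rangle=\cK*\langle s\rangle$ in $A_2$.

By \eqref{eq:free}, this subgroup is isomorphic to $\langle\cK,\beta\rangle\subset\Gin$, by the map that is the identity on $\cK$ and sends $s$ to $\beta$. Use this isomorphism to define
\[L_n=A_2*_{\cK*\Z}\Gin .\]
The decomposition \eqref{eq:amalgam} gives a homomorphism $\Gamma(\theta_0)\to L_n$. It is injective on $\Gin$, and in particular on $\cI(\theta_0)$.

In $L_n$ we have
\[\zeta=z_0^2\,x\,(\beta x\beta^{-1})^{-1}=u^{4n-2}\,x\,u^{3n-2}=u^nx,\]
so $\zeta^2=x^2$. By Proposition~\ref{prop:strands}, we obtain a homomorphism $f\colon\Gamma(\theta)\to Q\to L_n$. The statement there about longitudes shows that $f$ is injective on $\cI(\theta)$. Finally, \eqref{eq:gz} gives $f(g)=u^nx$ and
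\[f(z)=(u^nx)\,u^{2n-1}\,(u^{-n}x^{-1})=u.\qedhere\]
\end{proof}

\subsection{Proof of Theorem A}

We have seen that $K$ is fibred of genus $2d$ and smoothly slice in $V$, and $V$ is contractible by Proposition~\ref{prop:contractible}. It remains to prove (b).

Let $D$ be a locally flat homotopy ribbon disc for $K$ in a compact acyclic topological 4-manifold $V'$. The disc has a normal bundle \cite[Section 9.3]{FQ90}, and its exterior $W$ has the homology of a circle. The boundary of $W$ is the zero surgery on $K$. This is $M_\theta$, because $M_\theta$ is a Dehn filling of the exterior of $K$ with infinite first homology. The meridian of $K$ is freely homotopic in $M_\theta$ to $\gamma^{\pm1}$, so
\[\pi_1(V')=\pi_1(W)/\ncl{\gamma}.\]

The surjection from the knot group to $\pi_1(W)$ factors through $\pi_1(M_\theta)$. Thus $W$ is a homotopy ribbon filling. By Theorem~B and \eqref{eq:completion}, there are an integer $n$ and a completion $\Theta'$ of $\theta$ such that
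\[\pi_1(V')\cong\big(\Gamma(\theta)*_{\cI(\theta)}\cG_{\Theta'}\big)\big/\ncl{g^{-1}z^nx}.\]
Let $f\colon\Gamma(\theta)\to L_n$ be as in Proposition~\ref{prop:quotient}. It kills $g^{-1}z^nx$ and is injective on $\cI(\theta)$. Together with the identity of $\cG_{\Theta'}$, it therefore defines a homomorphism
\[\pi_1(V')\to L_n*_{\cI(\theta)}\cG_{\Theta'}.\]
The group $\cG_{\Theta'}$ embeds in the target, so it embeds in $\pi_1(V')$. It contains $\pi_1(T_i)$, which is free of rank two. \qed

\begin{remark}
The knot $K$ is smoothly homotopy ribbon in some acyclic 4-manifold, so part (b) is not vacuous. To see this, replace $U$ by the solid torus with meridian $(0,1)$. Then $N$ becomes the handlebody $F\times I$, and the same construction produces an acyclic manifold in which the cocore is a homotopy ribbon disc.
\end{remark}

\begin{thebibliography}{GST10}

\bibitem[AR26]{AR26} I.~Agol and Q.~Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.

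\bibitem[Art47]{Art47} E.~Artin, \emph{Theory of braids}, Ann. of Math. 48 (1947), 101--126.

\bibitem[Bon83]{Bon83} F.~Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 237--270.

\bibitem[CG83]{CG83} A.~Casson and C.~McA.~Gordon, \emph{A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. 74 (1983), 119--137.

\bibitem[CL85]{CL85} A.~Casson and D.~Long, \emph{Algorithmic compression of surface automorphisms}, Invent. Math. 81 (1985), 295--303.

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fis26]{Fis26} S.~Fisher, \emph{On the cohomological dimension of kernels of maps to $\Z$}, Geom. Topol. 30 (2026), 373--388.

\bibitem[FQ90]{FQ90} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[GST10]{GST10} R.~Gompf, M.~Scharlemann and A.~Thompson, \emph{Fibered knots and potential counterexamples to the Property 2R and Slice-Ribbon Conjectures}, Geom. Topol. 14 (2010), 2305--2347.

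\bibitem[Jac69]{Jac69} W.~Jaco, \emph{Heegaard splittings and splitting homomorphisms}, Trans. Amer. Math. Soc. 144 (1969), 365--379.

\bibitem[JS79]{JS79} W.~Jaco and P.~Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979), no.~220.

\bibitem[Joh79]{Joh79} K.~Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem[Kaw09]{Kaw09} A.~Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. 25 (2009), 177--192.

\bibitem[Kir97]{Kir97} R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. 2.2, 1997, 35--473.

\bibitem[Koc06]{Koc06} D.~Kochloukova, \emph{Some Novikov rings that are von Neumann finite and knot-like groups}, Comment. Math. Helv. 81 (2006), 931--943.

\bibitem[LM15]{LM15} K.~Larson and J.~Meier, \emph{Fibered ribbon disks}, J. Knot Theory Ramifications 24 (2015); arXiv:1410.4854.

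\bibitem[LR02]{LR02} C.~Leininger and A.~Reid, \emph{The co-rank conjecture for 3-manifold groups}, Algebr. Geom. Topol. 2 (2002), 37--50.

\bibitem[LS77]{LS77} R.~Lyndon and P.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Mil68]{Mil68} J.~Milnor, \emph{Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968, 115--133.

\bibitem[Miy94]{Miy94} K.~Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. 341 (1994), 1--44.

\bibitem[Ota96]{Ota96} J.-P.~Otal, \emph{Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3}, Ast\'erisque 235 (1996).

\bibitem[Sik87]{Sik87} J.-C.~Sikorav, \emph{Homologie de Novikov associ\'ee \`a une classe de cohomologie r\'eelle de degr\'e un}, th\`ese, Universit\'e Paris-Sud, 1987. See also D.~Kielak, \emph{The Bieri--Neumann--Strebel invariants via Newton polytopes}, Invent. Math. 219 (2020), 1009--1068.

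\bibitem[Sta68]{Sta68} J.~Stallings, \emph{On torsion-free groups with infinitely many ends}, Ann. of Math. 88 (1968), 312--334.

\end{thebibliography}

\end{document}
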